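\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\HH}{\mathbb H}
\newcommand{\II}{\mathbb I}
\newcommand{\TT}{\mathbb T}
\newcommand{\EE}{\mathbb E}

\title{Couplings, Blow-ups, and Forcing Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A bipartite graph is Sidorenko if random graphs asymptotically minimize its density at every given edge density, and forcing if only quasi-random graphs attain the random value.
Kiem, Parczyk, and Spiegel showed that balanced blow-ups of Sidorenko graphs are forcing.
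We prove a coupling theorem and use it to dispense with the Sidorenko hypothesis: the $m$-fold blow-up of every bipartite graph of maximum degree $\Delta\ge2$ is Sidorenko and forcing once $m\ge96\Delta$, regardless of its number of vertices.
We also show that replacing each edge of any regular graph by eight paths of the same even length gives a forcing graph.
\end{abstract}

\section{Introduction}

Which subgraph densities are minimized by random graphs, and which of them detect quasi-randomness?
Write $v_G$ and $e_G$ for the numbers of vertices and edges of a graph $G$, and $t(G,H)$ for the proportion of maps $V_G\to V_H$ that are homomorphisms.
The graph $G$ is \emph{Sidorenko} if every graph $H$ satisfies
\begin{equation}\label{eq:sid}
t(G,H)\ge t(K_2,H)^{e_G}.
\end{equation}
By taking limits, \eqref{eq:sid} then holds with any graphon $W$ in place of $H$.
The graph $G$ is \emph{forcing} if every graphon with $t(K_2,W)=p\in(0,1)$ and $t(G,W)=p^{e_G}$ equals $p$ almost everywhere.
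This is equivalent to the usual definition through quasi-random sequences~\cite[Section~16.7.1]{Lov}.

We first recall what is known about these properties, with an emphasis on blow-ups, and then state our results.

\subsection{History of the two conjectures and of blow-ups}

Sidorenko~\cite{Sid} and Erd\H{o}s and Simonovits~\cite{ES} conjectured that all bipartite graphs satisfy \eqref{eq:sid}.
The known cases include trees, even cycles, and complete bipartite graphs~\cite{Sid}, weakly norming graphs~\cite{Hat}, graphs with a vertex complete to the opposite part~\cite{CFS}, and several recursively defined classes obtained by entropy methods~\cite{LS,KLL,Sze,CKLL}.
Chung, Graham, and Wilson~\cite{CGW} proved that $C_4$ is forcing, and the forcing conjecture~\cite{ST,CFS} predicted the same for each bipartite graph containing a cycle.
A recent preprint of OpenAI~\cite{OAI} refutes both conjectures with one connected bipartite graph on $35$ vertices and $66$ edges.
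Our proofs do not use this example, but it shows that assuming a bipartite graph to be Sidorenko is a real restriction.

Let $G$ be bipartite with parts $A$ and $B$.
We write $G[q,m]$ for the graph in which each vertex of $A$ is replaced by $q$ twins and each vertex of $B$ by $m$ twins.
Thus $G[m]=G[m,m]$ is the balanced \emph{$m$-fold blow-up}.
Kiem, Parczyk, and Spiegel~\cite[Theorem~2.4]{KPS} proved an adjoint theorem for graph substitutions, which transports the Sidorenko inequality from a base graph to graphs built from it.
Its first application is that $G[m]$ is forcing for all $m\ge2$, provided that $G$ is Sidorenko and has an edge~\cite[Proposition~1.1]{KPS}.

For an arbitrary base graph, the best result we know of is due to Conlon and Lee~\cite{CL}.
They proved that $G[1,m]$, and hence $G[m]$, is Sidorenko for $m\ge|A|!/(|A|-r)!$, where $r$ is the largest degree in $B$.
If all degrees in $B$ equal $r$, they need only $m\ge\binom{|A|}{r}/|B|$.
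For an $r$-regular graph with $n$ vertices in each part and $r$ fixed, this threshold has order $n^{r-1}$.

\subsection{New forcing graphs}

Our main result applies to every bipartite graph, and its threshold does not involve the number of vertices.

\begin{theorem}\label{thm:main}
Let $G$ be a bipartite graph with parts $A,B$ and at least one edge.
Let $r\ge2$ be an integer and $K\ge1$ a real number such that all degrees in $B$ are at most $r$ and all degrees in $A$ are at most $r^K$.
If $m\ge96Kr$, then $G[2,m]$ is Sidorenko, and $G[m]$ is Sidorenko and forcing.

In particular, if $G$ has maximum degree $\Delta\ge2$, then $G[m]$ is Sidorenko and forcing for every $m\ge96\Delta$.
\end{theorem}

We know of no earlier threshold depending on $\Delta$ alone, for either property.
If the degrees in $B$ are bounded, the threshold grows only logarithmically with the degrees in $A$.
For graphs that are dense or nearly regular on one side, a shorter argument gives better bounds.
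Let $\Gamma_G$ be the graph on $A$ in which two distinct vertices are adjacent if they have a common neighbor in $G$.

\begin{proposition}\label{prop:regular}
Let $G$ be a bipartite graph with nonempty parts $A,B$ and no isolated vertices, and let the integer $D\ge1$ bound the degrees of $\Gamma_G$.
If $m\ge3$ and
\[
m\ge \frac{|A|}{e_G}\,\min\{24D,\;4|A|\},
\]
then $G[2,m]$ is Sidorenko, and $G[m]$ is Sidorenko and forcing.
\end{proposition}

Hence $m\ge4|A|$ always suffices for balanced blow-ups, in place of the general bound $|A|!$ that follows from~\cite{CL}.
For $r$-regular graphs with $r\ge2$, it is enough that $m\ge24(r-1)$.
The counterexample of~\cite{OAI} has a part with at most $17$ vertices, so its $m$-fold blow-up is forcing for every $m\ge18$.

The method also applies to other substitution operators of~\cite{KPS}, and there the base graph need not even be bipartite.
A \emph{gadget} is a graph $F$ on $([2]\times[a])\sqcup[b]$ with at least one edge, in which $[2]\times[a]$ is independent and some automorphism exchanges $(1,i)$ and $(2,i)$ for all $i\in[a]$.
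The graph $L_F(G)$, called $L_{F,a,b,0}(G)$ in~\cite{KPS}, has a copy of $[a]$ for each vertex of $G$.
For each edge of $G$, the two corresponding copies are joined by a copy of $F$ with $b$ new vertices.
Let $qF$ be the gadget formed by gluing $q$ copies of $F$ along $[2]\times[a]$.

\begin{proposition}\label{prop:gadget}
Let $G$ be any graph with maximum degree $\Delta\ge1$, let $F$ be a gadget, and let $q\ge4\Delta v_G/e_G$ be an integer.
Then every graphon $W$ satisfies
\begin{equation}\label{eq:gadget}
t(L_{qF}(G),W)\ge t(L_F(K_{4\Delta}),W)^{qe_G/\binom{4\Delta}{2}}.
\end{equation}
Consequently, for every $k\ge1$, replacing each edge of $G$ by $q$ internally disjoint paths of length $2k$ gives a graph that is Sidorenko and forcing.
If $G$ is regular, then $q=8$ suffices.
\end{proposition}

For arbitrary $G$, the Sidorenko property of these path substitutions was known for $q\ge\binom{v_G}{2}/e_G$, by Conlon and Lee~\cite{CL} when $k=1$ and by Im, Li, and Liu~\cite{ILL} in general; see also Zhao~\cite{Zhao}.
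Every $q\ge1$ works if $G$ satisfies the Kohayakawa--Nagle--R\"odl--Schacht conjecture~\cite{CKLL,ILL}.

\medskip
\noindent\textbf{Outline.}
Section~\ref{sec:coupling} contains the coupling theorem on which all three results rest.
We deduce Theorem~\ref{thm:main} and Proposition~\ref{prop:regular} in Section~\ref{sec:blowup} and Proposition~\ref{prop:gadget} in Section~\ref{sec:adjoints}.
Section~\ref{sec:remarks} lists some open questions.

\section{The technical coupling theorem}\label{sec:coupling}

Entropy and mutual information, denoted by $\HH$ and $\II$, are applied only to random variables with finitely many values.
We abbreviate $(Z_1,\dots,Z_{c-1})$ to $Z_{<c}$.
The \emph{total correlation} of $Z=(Z_1,\dots,Z_N)$ is
\[
\TT(Z)=\sum_{c=1}^N\HH(Z_c)-\HH(Z)=\sum_{c=1}^N\II(Z_c;Z_{<c})\ge0.
\]
When the $Z_c$ are themselves pairs, each pair counts as one argument of $\TT$.

Given a graph $\Gamma$ and a reference sequence $Z$, we want random variables on the vertices of $\Gamma$ that look like a part of $Z$ on every clique and have small total correlation.

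\begin{theorem}\label{thm:coupling}
Let $Z=(Z_1,\dots,Z_N)$ be a sequence of random variables and $\Gamma$ a graph.
For each $a\in V_\Gamma$, let $\Lambda_a\subseteq[N]$ satisfy $|\Lambda_a|>\deg_\Gamma(a)$, and put $\tau_a=\TT(Z_1,\dots,Z_{\max\Lambda_a})$.
Then there are a proper coloring $\gamma$ of $\Gamma$ with $\gamma(a)\in\Lambda_a$, random variables $z=(z_a)_{a\in V_\Gamma}$, and real numbers $\kappa_a\ge0$ such that
\begin{enumerate}[label=(\roman*)]
\item for every clique $C$ of $\Gamma$, the tuples $(z_a)_{a\in C}$ and $(Z_{\gamma(a)})_{a\in C}$ have the same distribution;
\item $\TT(z)\le\sum_a\kappa_a$;
\item $(|\Lambda_a|-\deg_\Gamma(a))\,\kappa_a\le\tau_a+\sum_{s\in N_\Gamma(a)}\kappa_s$ for every $a\in V_\Gamma$.
\end{enumerate}
\end{theorem}

Suppose that all degrees are at most $D$ and all lists equal $[4D]$.
Summing (iii) gives $3D\sum_a\kappa_a\le v_\Gamma\TT(Z)+D\sum_a\kappa_a$, and hence the following.

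\begin{corollary}\label{cor:coupling}
If $\Gamma$ has maximum degree at most $D$, where $D\ge1$, and $Z=(Z_1,\dots,Z_{4D})$, then there are a proper coloring $\gamma$ and random variables $z$ satisfying {\rm(i)} and $\TT(z)\le v_\Gamma\TT(Z)/(2D)$.
\end{corollary}

The proof uses conditionally independent copies, as does Szegedy's approach to Sidorenko's conjecture~\cite{Sze}.
It keeps every vertex compatible with the reference variables that are still to be used, in the manner of the nested dependent random choice of Fox and Sudakov~\cite{FS}.
Very recently, Dragani\'c and Sudakov~\cite{DS} used the presence of many cliques to bound Ramsey numbers and Ramsey multiplicities of sparse graphs.
Corollary~\ref{cor:coupling} applied to a random clique is a statement of the same kind, and we claim no priority for that principle.

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
For an induced subgraph $J$ of $\Gamma$, let $\mathcal C(J)$ be the set of its proper colorings from the lists.
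For $a\in V_J$ we have
\begin{equation}\label{eq:colorings}
|\mathcal C(J)|\ge(|\Lambda_a|-\deg_\Gamma(a))\,|\mathcal C(J-a)|,
\end{equation}
so all these sets are nonempty.

Fix $J$ and $\gamma\in\mathcal C(J)$.
Sample $Z$, and then process the vertices of $J$ by decreasing color, breaking ties by a fixed order of $V_\Gamma$.
Suppose that $a$ is next, let $c=\gamma(a)$, and let $S$ be the set of its neighbors in $J$ of larger color.
The joint distribution of $Z$ and $z_S=(z_s)_{s\in S}$ is already defined.
Using fresh randomness, sample $z_a$ from the conditional distribution of $Z_c$ given the observed value of $(Z_{<c},z_S)$.
Then
\begin{equation}\label{eq:copy}
(z_a,Z_{<c},z_S)\quad\text{and}\quad(Z_c,Z_{<c},z_S)\quad\text{have the same distribution.}
\end{equation}
Moreover, given $(Z_{<c},z_S)$, the variable $z_a$ is independent of $Z$ and the tuple $z_{\mathrm{prev}}$ of all previously sampled variables, taken jointly.
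We may therefore define
\begin{equation}\label{eq:cost}
\kappa(J,\gamma,a)=\II(z_a;Z,z_{\mathrm{prev}})=\II(Z_c;Z_{<c},z_S).
\end{equation}
The chain rule gives
\begin{equation}\label{eq:total}
\TT(z)\le\sum_{a\in V_J}\kappa(J,\gamma,a).
\end{equation}

We claim that if $C$ is a clique of $J$ whose smallest color is $c$, then $((z_s)_{s\in C},Z_{<c})$ is distributed as $((Z_{\gamma(s)})_{s\in C},Z_{<c})$.
Let $a\in C$ have color $c$.
Since $C\setminus\{a\}\subseteq S$, by \eqref{eq:copy} we can replace $z_a$ by $Z_c$ without changing the distribution.
If $C=\{a\}$, we are done.
Otherwise all colors in $C\setminus\{a\}$ exceed $c$, and the claim follows by induction on $|C|$.
Thus (i) holds for every coloring.

It remains to choose a good coloring.
Fix $a\in V_J$ and $\gamma'\in\mathcal C(J-a)$, and let $z$ be the variables constructed for $(J-a,\gamma')$.
List the neighbors of $a$ in $J$ as $s_1,\dots,s_d$ in the order in which they are processed.
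Call $c\in\Lambda_a$ \emph{free} if it is not the color of any $s_j$, and let $\gamma_c$ extend $\gamma'$ by $a\mapsto c$.
The constructions for $(J,\gamma_c)$ and $(J-a,\gamma')$ agree on $Z$ and on all vertices of color larger than $c$.
The $s_j$ of color larger than $c$ form an initial segment, so \eqref{eq:cost} and the chain rule give
\[
\kappa(J,\gamma_c,a)=\II(Z_c;Z_{<c})+\sum_{j:\,\gamma'(s_j)>c}\II(Z_c;z_{s_j}\mid Z_{<c},z_{s_1},\dots,z_{s_{j-1}}).
\]
All terms are nonnegative and refer to a single probability space, which does not depend on $c$.
Summing over the free colors and applying the chain rule in the index $c$, we obtain
\begin{equation}\label{eq:telescoping}
\sum_{c\text{ free}}\kappa(J,\gamma_c,a)
\le\tau_a+\sum_{j=1}^d\II(Z;z_{s_j}\mid z_{s_1},\dots,z_{s_{j-1}})
\le\tau_a+\sum_{j=1}^d\kappa(J-a,\gamma',s_j).
\end{equation}

Let $\bar\kappa(J,a)$ be the average of $\kappa(J,\gamma,a)$ over $\gamma\in\mathcal C(J)$, and let $\kappa_a$ be the maximum of $\bar\kappa(J,a)$ over all induced subgraphs $J$ containing $a$.
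Summing \eqref{eq:telescoping} over $\gamma'$ gives
\[
|\mathcal C(J)|\,\bar\kappa(J,a)\le|\mathcal C(J-a)|\Big(\tau_a+\sum_{s\in N_\Gamma(a)}\kappa_s\Big),
\]
which together with \eqref{eq:colorings} proves (iii).
Finally, for $J=\Gamma$ the average of the right side of \eqref{eq:total} is at most $\sum_a\kappa_a$, so some coloring satisfies (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Proposition~\ref{prop:regular}}\label{sec:blowup}

We construct a random homomorphism from $G[2,m]$ with large entropy.
Theorem~\ref{thm:coupling} places the twin pairs over $A$ so that the pairs over each neighborhood $N_G(b)$ have a common neighbor.
This loses entropy, but the loss is controlled by how far the host graph is from random when tested against $K_{2,k}$.
By correlating the two twins in a pair, we turn the same deviation into a gain at every vertex over $B$.

Deleting isolated vertices changes no density, so we assume that $G$ has none, and we write $d_a=\deg_G(a)$.
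Fix a host graph $H$ with $n$ vertices and $p=t(K_2,H)>0$; for $p=0$, inequality \eqref{eq:sid} is trivial.
Let $\nu$ be the uniform distribution on the $pn^2$ ordered pairs of adjacent vertices.
As in~\cite{Sze}, we consider only random homomorphisms under which every edge has distribution $\nu$.
For $(X,Y)\sim\nu$, put
\[
h=\HH(X)=\HH(Y)\le\log n,\qquad \iota=\II(X;Y)=2h-\log(pn^2).
\]

\begin{definition}
A \emph{cherry} is a pair $(Z,Y)$ with $Z=(X,X')$ such that $(X,Y)\sim\nu$ and $(X',Y)\sim\nu$.
Its \emph{cost} is $\delta=\II(X;X')$ and its \emph{gain} is $\eta=2\iota-\II(Z;Y)$.
For $k\ge1$, let
\[
\theta(k)=\max\,(\eta-\delta/k),
\]
where the maximum is over all cherries.
A cherry attaining it is \emph{$k$-optimal}.
\end{definition}

The maximum exists by compactness, and $\theta$ is nondecreasing since $\delta\ge0$.
In the \emph{plain} cherry, $X$ and $X'$ are conditionally independent given $Y$.
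For this cherry $\II(Z;Y)=(2h-\delta)-2(h-\iota)$, so $\eta=\delta\ge0$.
In particular, $\theta(k)\ge0$ for all $k\ge1$.

The variable $Y$ has the same distribution in all cherries.
Any $M$ cherries can therefore be glued to a \emph{star} $(Z_1,\dots,Z_M,Y)$, in which the $Z_c$ are conditionally independent given $Y$ and $(Z_c,Y)$ is the $c$th cherry.
We denote its cost and gain by $\delta_c$ and $\eta_c$.
Sampling inside a random neighborhood in this way is the entropy form of dependent random choice~\cite{CFS,LS}.

We need three lemmas, whose proofs are given at the end of the section.

\begin{lemma}\label{lem:star}
Every star satisfies $\TT(Z_1,\dots,Z_M)\le2M\theta(2M)+\sum_{c=1}^M(\delta_c-2\eta_c)$.
\end{lemma}

\begin{lemma}\label{lem:criterion}
Let $(Z_1,\dots,Z_M,Y)$ be a star and $\gamma:A\to[M]$ a proper coloring of $\Gamma_G$.
Suppose that $z=(z_a)_{a\in A}$ satisfies Theorem~\ref{thm:coupling}{\rm(i)} for $\Gamma_G$, and that
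\begin{equation}\label{eq:criterion}
\TT(z)\le\sum_{a\in A}\big(md_a\eta_{\gamma(a)}-\delta_{\gamma(a)}\big).
\end{equation}
Then $t(G[2,m],H)\ge p^{2me_G}$.
\end{lemma}

\begin{lemma}\label{lem:forcing}
Let $F$ be a bipartite graph with parts $A,B$ in which some vertex of $A$ has degree at least two.
If $F[q,1]$ is Sidorenko, then $F[q',1]$ is Sidorenko and forcing for every $q'>q$.
\end{lemma}

Apply Lemma~\ref{lem:forcing} with $F=G[1,m]$, $q=2$, and $q'=m\ge3$.
It shows that for both Theorem~\ref{thm:main} and Proposition~\ref{prop:regular} it is enough to prove that $G[2,m]$ is Sidorenko.
We therefore only have to arrange \eqref{eq:criterion}.

\begin{proof}[Proof of Proposition~\ref{prop:regular}]
Form a star from $M$ copies of a $2M$-optimal cherry with cost $\delta$ and gain $\eta$.
Then $2M\theta(2M)=2M\eta-\delta\ge0$, so Lemma~\ref{lem:star} gives
\[
\TT(Z_1,\dots,Z_M)\le(M-1)\delta,
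\]
and the right side of \eqref{eq:criterion} is at least $\big(\frac{me_G}{2M}-|A|\big)\delta$.

If $me_G\ge4|A|^2$, take $M=|A|$, any bijection $\gamma$, and $z_a=Z_{\gamma(a)}$.
Then $\TT(z)\le|A|\delta$, and \eqref{eq:criterion} holds.
If $me_G\ge24D|A|$, take $M=4D$.
Corollary~\ref{cor:coupling} gives $\TT(z)\le2|A|\delta$, and \eqref{eq:criterion} holds again.
\end{proof}

When the degrees in $A$ vary widely, a vertex of small degree cannot pay for a cherry that is optimal at a large scale.
We then use an optimal cherry only above a suitable degree threshold and the plain cherry below it.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $\Gamma=\Gamma_G$, and let $w_a$ be the power of two with $d_a\le w_a<2d_a$.
The closed neighborhood $N_\Gamma[a]$ satisfies
\begin{equation}\label{eq:degree}
|N_\Gamma[a]|\le(r-1)d_a+1\le rw_a.
\end{equation}

\emph{The threshold.}
For each power of two $w$, put
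\[
\varphi(w)=\theta(16rw),\qquad S(w)=w\,\varphi(w)\,|\{a\in A:w_a=w\}|.
\]
Choose $w_*\in\{w_a:a\in A\}$ to maximize $S(w)w^{-1/K}$.
Call $a$ \emph{high} if $w_a\ge w_*$ and \emph{low} otherwise.
Fix a $16rw_*$-optimal cherry.
Its cost $\delta$ and gain $\eta$ satisfy
\begin{equation}\label{eq:eta}
\eta=\varphi(w_*)+\frac{\delta}{16rw_*}\ge0.
\end{equation}
We bound both sides of \eqref{eq:criterion} in terms of the nonnegative quantities
\[
P=\varphi(w_*)\sum_{a\text{ high}}w_a,\qquad Q=\frac{\delta}{w_*}\sum_{a\text{ high}}w_a.
\]
Since $S(w_*)\le P$, the choice of $w_*$ gives $S(w)\le(w/w_*)^{1/K}P$ for every power of two $w$.
Also $\sum_{i\ge0}2^{-i/K}\le2K$, because $1-2^{-x}\ge x/2$ on $[0,1]$.
Summing downwards from $w_*$, and then from $\max_aw_a<2r^K$, we get
\begin{align}
\sum_{a\in A}w_a\,\varphi(\min\{w_a,w_*\})&=P+\sum_{w<w_*}S(w)\le2KP,\label{eq:below}\\
\sum_{a\text{ high}}w_a\,\varphi(w_a)&=\sum_{w\ge w_*}S(w)\le2K(2r^K)^{1/K}P\le4KrP.\label{eq:above}
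\end{align}

\emph{The lists.}
Form a star whose first $4rw_*$ cherries are plain and whose next $4r\max_aw_a$ cherries are copies of the fixed optimal one.
Define
\[
\ell_a=\min\Big\{w_*,\max_{s\in N_\Gamma[a]}w_s\Big\},\qquad u_a=\max\{1,w_a/w_*\},
\]
and
\[
\Lambda_a=\begin{cases}
\{1,\dots,4r\ell_a\}&\text{if $a$ is low},\\
\{4rw_*+1,\dots,4r(w_*+w_a)\}&\text{if $a$ is high}.
\end{cases}
\]
Thus low vertices can receive only plain cherries, and high vertices only the optimal one.
For low $a$ we have $u_a=1$ and $\ell_a\ge w_a$, while for high $a$ we have $\ell_a=w_*$ and $u_a\ell_a=w_a$.
In both cases $|\Lambda_a|=4ru_a\ell_a$, and $\deg_\Gamma(a)\le ru_a\ell_a$ by \eqref{eq:degree}.
Let $\gamma$, $z$, and $\kappa_a$ be given by Theorem~\ref{thm:coupling}.

\emph{The total correlation.}
Dividing (iii) by $\ell_a$ yields
\[
3ru_a\kappa_a\le\frac{\tau_a}{\ell_a}+\sum_{s\in N_\Gamma(a)}\frac{\kappa_s}{\ell_a}.
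\]
Every neighbor $a$ of $s$ has $\ell_a\ge\min\{w_*,w_s\}=w_s/u_s$.
Hence $\sum_{a\in N_\Gamma(s)}1/\ell_a\le ru_s$ by \eqref{eq:degree}.
Summing over $a$ and using (ii), we obtain
\begin{equation}\label{eq:weighted}
\TT(z)\le\sum_{a\in A}u_a\kappa_a\le\frac1{2r}\sum_{a\in A}\frac{\tau_a}{\ell_a}.
\end{equation}
We bound $\tau_a$ by Lemma~\ref{lem:star} with $M=\max\Lambda_a$.
A plain cherry has $\delta_c-2\eta_c\le0$, and an optimal one has $\delta_c-2\eta_c\le\delta$ by \eqref{eq:eta}.
As $\theta$ is nonnegative and nondecreasing,
\[
\tau_a\le\begin{cases}
8r\ell_a\varphi(\ell_a)&\text{if $a$ is low},\\
16rw_a\varphi(w_a)+4rw_a\delta&\text{if $a$ is high}.
\end{cases}
\]
Since $\ell_a=w_*\ge1$ for high $a$, inequality \eqref{eq:weighted} gives
\[
\TT(z)\le4\sum_{a\text{ low}}\varphi(\ell_a)+8\sum_{a\text{ high}}w_a\varphi(w_a)+2Q.
\]
Assign each low $a$ to a vertex $s\in N_\Gamma[a]$ with $w_s$ largest, so that $\ell_a=\min\{w_s,w_*\}$.
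By \eqref{eq:degree}, at most $rw_s$ vertices are assigned to $s$.
The first sum is therefore at most $2KrP$ by \eqref{eq:below}.
With \eqref{eq:above}, we conclude that
\begin{equation}\label{eq:loss}
\TT(z)\le40KrP+2Q.
\end{equation}

\emph{The gain.}
Low vertices contribute nonnegative terms to the right side of \eqref{eq:criterion}, because the plain cherry has equal cost and gain.
A high vertex contributes at least $\frac m2w_a\eta-\frac{w_a}{w_*}\delta$.
By \eqref{eq:eta} and $m\ge96Kr$, the right side of \eqref{eq:criterion} is thus at least
\[
\frac m2P+\Big(\frac m{32r}-1\Big)Q\ge48KrP+2Q.
\]
Together with \eqref{eq:loss}, this proves \eqref{eq:criterion}.
\end{proof}

We turn to the lemmas.
For a star and a set $C\subseteq[M]$, write $Z_C=(Z_c)_{c\in C}$.
Conditional independence gives
\begin{equation}\label{eq:center}
\II(Y;Z_C)=\HH(Z_C)-\sum_{c\in C}\HH(Z_c\mid Y)=\sum_{c\in C}(2\iota-\eta_c)-\TT(Z_C).
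\end{equation}

\begin{proof}[Proof of Lemma~\ref{lem:star}]
Let $X_1,\dots,X_{2M}$ be the coordinates of the pairs in $Z=(Z_1,\dots,Z_M)$, and let $Y'$ be a conditionally independent copy of $Y$ given $Z$.
We expand $T=\TT(Y,Y',X_1,\dots,X_{2M})$ in two orders.

Since $\nu$ is symmetric, each $((Y,Y'),X_i)$ is a cherry of cost $\II(Y;Y')$.
The definition of $\theta$ therefore gives $\II(X_i;Y,Y')+\II(Y;Y')/(2M)\ge2\iota-\theta(2M)$.
Revealing $Y$ and $Y'$ first, we get
\[
T\ge\II(Y;Y')+\sum_{i=1}^{2M}\II(X_i;Y,Y')\ge4M\iota-2M\theta(2M).
\]
Revealing $Z$ first, and using $\II(Y';Z,Y)=\II(Y;Z)$ and \eqref{eq:center}, we get
\[
T=\sum_{c=1}^M\delta_c+\TT(Z)+2\II(Y;Z)=4M\iota+\sum_{c=1}^M(\delta_c-2\eta_c)-\TT(Z).
\]
Comparing the two expressions proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:criterion}]
Map the two twins of $a\in A$ to the coordinates of $z_a$.
For $b\in B$, the set $N_G(b)$ is a clique of $\Gamma_G$, so $(z_a)_{a\in N_G(b)}$ is distributed as $(Z_{\gamma(a)})_{a\in N_G(b)}$.
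Given $z$, choose the images of all remaining vertices independently.
For each twin of $b$, use the distribution of $Y$ conditioned on $Z_{\gamma(a)}=z_a$ for all $a\in N_G(b)$.
This defines a random homomorphism $x$ from $G[2,m]$ to $H$ under which every edge has distribution $\nu$.

Let $v$ and $e=2me_G$ be the numbers of vertices and edges of $G[2,m]$.
By \eqref{eq:center} and \eqref{eq:criterion}, the total correlation of the $v$ coordinates of $x$ is
\begin{align*}
\TT(x)&=\sum_{a\in A}\delta_{\gamma(a)}+\TT(z)+m\sum_{b\in B}\II\big(Y;Z_{\gamma(N_G(b))}\big)\\
&\le\sum_{a\in A}\delta_{\gamma(a)}+\TT(z)+m\sum_{a\in A}d_a(2\iota-\eta_{\gamma(a)})\le e\iota.
\end{align*}
There are no isolated vertices, so $2e\ge v$, and
\[
\log\big(n^v\,t(G[2,m],H)\big)\ge\HH(x)\ge vh-e\iota=e\log(pn^2)-(2e-v)h\ge\log(n^vp^e).\qedhere
\]
\end{proof}

The last lemma rests on the equality case in the comparison of two moments.
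Zhao~\cite{Zhao} uses the same device for locally dense graphons.

\begin{proof}[Proof of Lemma~\ref{lem:forcing}]
Let $W$ be a graphon with $p=t(K_2,W)$, and let $\mathcal X$ be the space of $[0,1]$-valued functions in $L^1[0,1]$.
The function
\[
\Phi\big((g_b)_{b\in B}\big)=\prod_{a\in A}\int_0^1\prod_{b\in N_F(a)}g_b(x)\,\mathrm dx
\]
is continuous on $\mathcal X^B$.
For $y\in[0,1]^B$, put $f(y)=\Phi((W(\cdot,y_b))_{b\in B})$.
Then $t(F[j,1],W)=\int f^j$ for all $j\ge1$.
Hence $\|f\|_{q'}\ge\|f\|_q\ge p^{e_F}$, and $F[q',1]$ is Sidorenko.

Suppose that $p\in(0,1)$ and $\|f\|_{q'}=p^{e_F}$.
The two norms then agree, so $f=p^{e_F}$ almost everywhere.
Let $\lambda$ be the distribution of $W(\cdot,y)\in\mathcal X$ for uniform $y\in[0,1]$.
By continuity, $\Phi=p^{e_F}$ at every point of $(\operatorname{supp}\lambda)^B$, including its diagonal.
As $\mathcal X$ is separable, $\operatorname{supp}\lambda$ has full measure.
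Thus, for almost every $y\in[0,1]$, Jensen's inequality gives
\[
p^{e_F}=\prod_{a\in A}\int_0^1W(x,y)^{\deg_F(a)}\,\mathrm dx\ge\Big(\int_0^1W(x,y)\,\mathrm dx\Big)^{e_F}.
\]
The last integral is therefore at most $p$ and has mean $p$, so it equals $p$ for almost every $y$.
Since $p>0$, Jensen's inequality is then tight in every factor.
A factor with $\deg_F(a)\ge2$ shows that $W=p$ almost everywhere.
\end{proof}

\section{Adjoints applied to arbitrary graphs}\label{sec:adjoints}

In~\cite{KPS}, the inequality transported through an adjunction is the Sidorenko inequality of the base graph.
The next lemma is a substitute that holds for all base graphs.
Here $U^q$ is the pointwise power of $U$.

\begin{lemma}\label{lem:power}
Let $G$ have maximum degree $\Delta\ge1$, and let $q\ge4\Delta v_G/e_G$ be real.
Then every graphon $U$ satisfies $t(G,U^q)\ge t(K_{4\Delta},U)^{qe_G/\binom{4\Delta}{2}}$.
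\end{lemma}

Suppose that $U$ is $\rho$-locally dense, meaning that $\int_{S\times S}U\ge\rho|S|^2$ for all measurable $S$.
Then $t(K_M,U)\ge\rho^{\binom M2}$ for every $M$~\cite{KNRS}, and the lemma gives $t(G,U^q)\ge\rho^{qe_G}$.
Zhao~\cite{Zhao} proved this for $q\ge\binom{v_G}{2}/e_G$.
For regular graphs, the lemma replaces that exponent by $8$.

\begin{proof}[Proof of Proposition~\ref{prop:gadget}]
For $y,y'\in[0,1]^a$, let $U(y,y')$ be the density of $F$ in $W$ with its two copies of $[a]$ fixed at $y$ and $y'$.
This is a graphon on $[0,1]^a$, and Fubini's theorem gives
\[
t(L_{qF}(G),W)=t(G,U^q),\qquad t(L_F(K_{4\Delta}),W)=t(K_{4\Delta},U).
\]
These are instances of the adjoint identity~\cite[Theorem~2.4]{KPS}.
Now \eqref{eq:gadget} follows from Lemma~\ref{lem:power}.

Let $F$ be the path of length $2k$ rooted at its ends, and let $S$ be the $1$-subdivision of $K_{4\Delta}$.
Conlon and Lee~\cite{CLnorm} proved that $S$ is weakly norming.
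As it contains a cycle, it is therefore Sidorenko and forcing~\cite{Hat,CFS,CLnorm}.
Let $W^{\circ k}$ be the kernel of the $k$th power of the integral operator $T_W$, and put $p=t(K_2,W)$.
Since paths are Sidorenko,
\[
t(L_F(K_{4\Delta}),W)=t(S,W^{\circ k})\ge t(K_2,W^{\circ k})^{e_S}\ge p^{ke_S}.
\]
With \eqref{eq:gadget} and $e_S=2\binom{4\Delta}2$, this gives $t(L_{qF}(G),W)\ge p^{2kqe_G}$, which is the Sidorenko inequality.

If equality holds and $p\in(0,1)$, then both inequalities in the last display are tight, so $W^{\circ k}$ is constant because $S$ is forcing.
We finish as in the proof of~\cite[Proposition~1.4]{KPS}.
The self-adjoint operators $T_W$ and $T_W^k$ have the same kernel, so $T_W$ annihilates all functions of mean zero.
By symmetry, $W$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:power}]
Both sides are continuous under $L^1$-convergence of graphons.
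We may thus assume that $U$ is a positive step function with $n$ equal steps, which we view as a function on $[n]^2$.
Recall that for a positive function $g$ on a finite set and a random element $x$ of that set,
\begin{equation}\label{eq:gibbs}
\log\sum g\ge\EE\log g(x)+\HH(x),
\end{equation}
with equality when the distribution of $x$ is proportional to $g$.

Put $M=4\Delta$, and choose $Z\in[n]^M$ with probability proportional to $\prod_{i<j}U(Z_i,Z_j)$.
This sequence is exchangeable.
With $\omega=\EE\log U(Z_1,Z_2)$ and $\beta=\log n-\HH(Z_1)\ge0$, the equality case of \eqref{eq:gibbs} reads
\[
\log t(K_M,U)=\tbinom M2\omega-M\beta-\TT(Z).
\]
Let $z$ be given by Corollary~\ref{cor:coupling} for $\Gamma=G$ and $D=\Delta$.
Under $z$, every vertex is distributed as $Z_1$ and every edge as $(Z_1,Z_2)$.
The number $\alpha=qe_G/\binom M2$ is at least $v_G/(2\Delta)$, so \eqref{eq:gibbs} gives
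\[
\log t(G,U^q)\ge qe_G\omega-v_G\beta-\frac{v_G}{2\Delta}\TT(Z)\ge qe_G\omega-\alpha\big(M\beta+\TT(Z)\big)=\alpha\log t(K_M,U).\qedhere
\]
\end{proof}

\section{Concluding Remarks}\label{sec:remarks}

We have not optimized the constants, and we do not know whether the threshold in Theorem~\ref{thm:main} has to grow at all.
The example of~\cite{OAI} excludes $m=1$, but we know of no bipartite graph $G$ with an edge for which $G[2]$ fails to be forcing.
Our linear bound arises because the coupling uses about $rd_a$ colors at a vertex $a$, whereas the twins of $a$ have only $md_a$ neighbors with which to pay for them.

There are two more modest questions.
The first is whether the factor $K$ can be removed, so that a degree bound on one side suffices.
The second is whether the doubling of $A$ can be avoided, as it is in~\cite{CL}: is $G[1,m]$ Sidorenko for some $m$ depending only on the maximum degree of $G$?
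Proposition~\ref{prop:gadget} gives a positive answer when $G$ is the $1$-subdivision of a graph and $B$ is the set of subdividing vertices.

\section*{Declaration of AI use}

This manuscript, including its mathematical arguments, was produced by an AI system.

\end{document}
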